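# Collapse into a Dirac mass in the fully parabolic Keller-Segel system with logarithmic sensitivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study
$$u_t=\Delta u-\chi\nabla\cdot\Big(\frac uv\nabla v\Big),\qquad v_t=\Delta v-v+u$$
under no-flux boundary conditions in a ball $\Omega\subset\mathbb R^n$, $n\ge3$. Lankeit and Winkler proved that mass does not concentrate if $\chi$ lies below an explicit threshold, which equals $\frac n{n-2}$ for $n\ge4$. We show that it does concentrate if $\chi$ is large; in high dimensions every $\chi\ge\frac32$ suffices. For an open set of smooth radial initial data, every limit of their approximation scheme contains a Dirac mass. If $\chi$ is large and the approximation leaves signal production unchanged, this Dirac mass absorbs the whole population, in the sense that the regular part of the limit satisfies
$$\int_0^\infty\!\!\int_\Omega u<\infty .$$

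**Math Subject Classification (2020):** 35B44, 35K55, 35D99, 92C17

## 1 Introduction

This paper concerns the problem
$$\begin{cases}u_t=\Delta u-\chi\nabla\cdot\big(\frac uv\nabla v\big),& x\in\Omega,\ t>0,\\ v_t=\Delta v-v+u,& x\in\Omega,\ t>0,\\ \partial_\nu u=\partial_\nu v=0,& x\in\partial\Omega,\ t>0,\\ u(\cdot,0)=u_0,\quad v(\cdot,0)=v_0,& x\in\Omega,\end{cases}\tag{1.1}$$
in which cells respond to relative gradients of a signal that they produce. In the classical Keller-Segel system, a positive amount of mass can gather in a single point ([6], [12], [3]). The response in (1.1) weakens where the signal is strong, and a basic question is whether this rules out such a collapse.

Much is known in the affirmative direction. Solutions are bounded if $\chi<\sqrt{2/n}$ ([15], [4]) and slightly beyond this value ([9], [11]). In the plane they are bounded for every $\chi$ ([1]). In convex domains, $\chi<\frac n{n-2}$ suffices if a small time constant is placed in the first equation ([5]).

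Lankeit and Winkler [10] treated $\chi<\sqrt8$ for $n=3$ and $\chi<\frac n{n-2}$ for $n\ge4$. They showed that solutions of a regularized problem are uniformly integrable, and that along a subsequence they converge to a generalized solution with $u\in L^1_{loc}$ and conserved mass. Zhigun [17] removed the restriction on $\chi$ by allowing a defect measure to appear in the limit, which leaves open whether mass actually concentrates.

In the opposite direction, Nagai and Senba [13] found blow-up in the parabolic-elliptic version of (1.1) for $\chi>\frac{2n}{n-2}$. Winkler [16] obtained arbitrarily large densities when a time constant is small. We are not aware of any result on concentration of mass in (1.1).

**Main results.** We prove that collapse occurs in every dimension $n\ge3$. Let $\Omega=B_R(0)$, let $\delta$ be the Dirac measure at the origin, and let $G$ be the Neumann Green function with $-\Delta G+G=\delta$. Since (1.1) is invariant under $(u,v)\mapsto(cu,cv)$, we normalize the mass and assume that
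$$u_0,v_0\in C^1(\overline\Omega)\ \text{are radial},\qquad u_0\ge0,\qquad \int_\Omega u_0=1,\qquad 0<v_0\le2G.\tag{1.2}$$
We measure the distance of the data from the formal equilibrium $(\delta,G)$ by
$$\mathcal E:=\int_\Omega|x|^2u_0\Big\{1+\ln\Big(1+\frac{|x|^2u_0}{v_0}\Big)+\Big|\ln\frac{v_0}G\Big|\Big\}+\int_\Omega|x|^2v_0\Big|\nabla\ln\frac{v_0}G\Big|^2+\int_\Omega\frac{(v_0-G)^2}G .$$
To continue solutions past singularities we use
$$u_{\varepsilon t}=\Delta u_\varepsilon-\chi\nabla\cdot\Big(\frac{S_\varepsilon(u_\varepsilon)}{v_\varepsilon}\nabla v_\varepsilon\Big),\qquad v_{\varepsilon t}=\Delta v_\varepsilon-v_\varepsilon+P_\varepsilon(u_\varepsilon),\tag{1.3}$$
with the initial and boundary conditions of (1.1), and with one of the choices
$$\text{(I)}\ \ S_\varepsilon(u)=u,\ \ P_\varepsilon(u)=\frac u{1+\varepsilon u};\qquad\qquad\text{(II)}\ \ S_\varepsilon(u)=\frac u{1+\varepsilon u},\ \ P_\varepsilon(u)=u.$$
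Scheme (I) is that of [10]. By Lemma 3.1 below, every sequence $\varepsilon\searrow0$ has a subsequence along which
$$u_\varepsilon(\cdot,t)\rightharpoonup u(\cdot,t)+m(t)\delta\quad\text{for all }t>0,\qquad\text{where } u(\cdot,t)\in L^1(\Omega),\quad m(t)=1-\int_\Omega u(\cdot,t).\tag{1.4}$$

**Theorem 1.1.** *There is an absolute constant $\chi_*$ with the following property. Let $n\ge3$ and $R>0$, and let $\chi>0$ satisfy*
$$\chi\ge\max\Big\{4,\frac{\chi_*}{(n-2)^2}\Big\}\tag{1.5}$$
*or*
$$\chi-\frac2{n-2}>\frac{(\chi^2+2\chi+4)^2}{8(\chi^2+2\chi+2)}.\tag{1.6}$$
*Then there exist $E_*,c,C>0$ with $CE_*\le1$ such that the following hold whenever (1.2) is satisfied and $\mathcal E\le E_*$.*

*(i) For either scheme, every limit (1.4) satisfies*
$$\frac1T\int_0^Tm(t)\,dt\ge c\qquad\text{for all }T\in[C\mathcal E,1].$$
*In particular, $u_\varepsilon$ is not uniformly integrable on $\Omega\times(0,1)$ along any sequence $\varepsilon\searrow0$.*

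*(ii) For scheme (II), every limit satisfies $\int_0^T(1-m)\le Ce^{CT}\mathcal E$ for all $T>0$. If (1.5) holds, then even*
$$\int_0^\infty\big(1-m(t)\big)\,dt\le C\mathcal E .$$

*(iii) The classical solution of (1.1) blows up no later than at time $C\mathcal E$.*

**Remark 1.2.** (i) Condition (1.6) holds for $\chi=3$ if $n\ge8$, for $\chi=2$ if $n\ge13$, and for all $\chi\in[\frac32,4]$ if $n\ge83$. So the existence theorem of [10] rests on a compactness property that fails for large $\chi$ in each dimension $n\ge3$, and for all $\chi\ge\frac32$ in high dimensions.

(ii) The admissible data contain an open set in the radial $C^1$ topology. They include every sufficiently concentrated bump $u_0$, paired with $v_0=(1-\Delta)^{-1}u_0$ (Lemma 8.1).

(iii) The estimates do not depend on the approximation. They hold for all solutions in the sense of Definition 2.1. In particular, no such solution reaches time $C\mathcal E$ while keeping its mass in $L^1(\Omega)$.

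(iv) We do not determine the critical value of $\chi$, and we do not compute $\chi_*$. Radial symmetry is essential to the proof.

**Plan of the paper.** Sections 2 and 3 introduce the solution class and show that it contains the limits of (1.3). In Section 4 we pass to the mass accumulation function $M$, as in [7], and to $V=v/G$. In a logarithmic radial variable, these solve an almost autonomous system on a half-line. We then look for functionals whose dissipation counts all mass outside the origin with the same weight, however close to the origin it lies.

Under (1.6), the product $M^p\sqrt V$ does this (Section 5). It is modelled on the products $u^pv^q$ in [15] and [10]. Under (1.5) we combine an entropy, the Fisher information of $V$, and a second moment (Section 6). The first two were combined by Lankeit [9] to prove boundedness in the plane, and the third underlies the parabolic-elliptic argument in [13]. The main new point is a weighted identity in which all cubic and quartic gradient terms cancel. Section 7 makes the resulting estimate global in time, and Section 8 completes the proof.

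## 2 A concept of radial solutions carrying a point mass

We assume (1.2) throughout and write $\Omega_*:=\overline\Omega\setminus\{0\}$ and $r=|x|$. Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $n$, $R$ and $\chi$.

**Definition 2.1.** Let $T_0\in(0,\infty]$. Let $u\ge0$ and $v>0$ be radial functions in $C^0(\Omega_*\times[0,T_0))\cap C^\infty(\Omega_*\times(0,T_0))$ that satisfy (1.1) for $x\ne0$, and put $m(t):=1-\int_\Omega u(\cdot,t)$. We call $(u,v)$ a *solution with point mass* if there is a measurable function $\tilde m$ with $0\le\tilde m\le m$ such that
$$v(\cdot,t)=e^{t(\Delta-1)}v_0+\int_0^te^{(t-\tau)(\Delta-1)}\big(u(\cdot,\tau)+\tilde m(\tau)\delta\big)\,d\tau\qquad\text{in }\Omega_*,\quad t\in(0,T_0).\tag{2.1}$$

Thus $\tilde m$ is the part of the point mass that produces signal. Classical solutions qualify with $m=\tilde m=0$. Local parabolic regularity gives $v(\cdot,t)\to v_0$ in $W^{1,2}_{loc}(\Omega_*)$ as $t\searrow0$.

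The next lemma uses only (2.1).

**Lemma 2.2.** *There is $C_0=C_0(n,R)\ge5$ such that $V:=v/G\le C_0$. Moreover, for each $T<T_0$,*
$$\int_0^T|V(r,t)-\tilde m(t)|\,dt\to0\qquad\text{as }r\searrow0 .$$

*Proof.* The Neumann heat kernel satisfies $\Gamma(x,z,t)\le C(1+t^{-n/2})e^{-|x-z|^2/(Ct)}$ ([2, Theorem 3.2.9]). Its mean over $|x|=r$ is therefore at most
$$C\min\{1+t^{-n/2},\ r^{1-n}(1+t^{-1/2})\},$$
uniformly in $z$. Multiplied by $e^{-t}$, this has integral at most $Cr^{2-n}\le CG(r)$ over $t>0$. The source in (2.1) is radial and has mass at most $1$, and $e^{t(\Delta-1)}v_0\le2G$. Hence $V\le C_0$.

For the second claim we divide the three contributions in (2.1) by $G$. That of $v_0$ tends to zero, since $v_0$ is bounded. That of $\tilde m$ is the convolution of $\tilde m$ with $e^{-t}\Gamma(x,0,t)/G(x)$, which is an approximate identity as $x\to0$. Finally, the averaged kernel is symmetric in $|x|$ and $|z|$, so the time integral of the contribution of $u$ is at most
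$$C\int_0^T\!\!\int_\Omega\min\{1,(r/|z|)^{n-2}\}\,u(z,\tau)\,dz\,d\tau .$$
This tends to zero by dominated convergence. $\square$

## 3 Limits of approximate problems

Both versions of (1.3) have global classical solutions. These are radial, have mass one, and satisfy $v_\varepsilon\ge e^{-t}\min v_0$. For (I) see [10, Section 3]. For (II), the bound $S_\varepsilon\le\frac1\varepsilon$ and the semigroup estimates in [14, Lemma 1.3] give a linear Volterra inequality for $\|u_\varepsilon\|_{L^\infty}+\|\nabla v_\varepsilon\|_{L^\infty}$, which excludes blow-up.

**Lemma 3.1.** *Every sequence $\varepsilon\searrow0$ has a subsequence along which $(u_\varepsilon,v_\varepsilon)$ converges locally uniformly in $\Omega_*\times[0,\infty)$ to a global solution with point mass, and (1.4) holds. For scheme (II) we have $\tilde m=m$.*

*Proof.* The functions $N_\varepsilon=\int_{B_r}v_\varepsilon$ and $M_\varepsilon=\int_{B_r}u_\varepsilon$ are uniformly bounded. They solve
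$$N_{\varepsilon t}=N_{\varepsilon rr}-\frac{n-1}rN_{\varepsilon r}-N_\varepsilon+\int_{B_r}P_\varepsilon(u_\varepsilon),\qquad M_{\varepsilon t}=M_{\varepsilon rr}-\Big(\frac{n-1}r+\chi\frac{S_\varepsilon(u_\varepsilon)}{u_\varepsilon}\frac{v_{\varepsilon r}}{v_\varepsilon}\Big)M_{\varepsilon r},$$
with $C^2$ initial data and with boundary values at $r=R$ that are uniformly Lipschitz in $t$.

We apply the local $W^{2,1}_p$ estimates of [8, Chapter IV, §§9–10] on sets $[r_0,R]\times[0,T]$. The first equation has a bounded source, so $v_{\varepsilon r}$ is bounded in $L^p$ for every $p<\infty$. The drift in the second equation is then bounded in these spaces, so $M_\varepsilon$ is bounded in $W^{2,1}_p$. Hence $u_\varepsilon$ and $v_\varepsilon$ are uniformly Hölder continuous on these sets. Schauder theory gives bounds of all orders for $t>0$.

A subsequence thus converges to a solution of (1.1) in $\Omega_*$, and mass conservation yields (1.4). Along a further subsequence, $\int_\Omega P_\varepsilon(u_\varepsilon)-\int_\Omega u$ converges weakly-$*$ in $L^\infty(0,\infty)$ to some $\tilde m$. We have $0\le\tilde m\le m$, and $\tilde m=m$ for (II). For $x\ne0$, the kernel $\Gamma(x,z,t)$ is uniformly continuous for $z$ near $0$ and bounded $t$. So we may pass to the limit in the variation-of-constants formula to obtain (2.1). $\square$

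## 4 Variables adapted to the singular equilibrium

From now on, $(u,v)$ is an arbitrary solution with point mass. With $\omega(r):=|\partial B_r|$ we introduce
$$s:=-\int_r^R\frac{dr'}{\omega G}\in(-\infty,0],\qquad\rho:=(\omega G)^2,\qquad a:=\frac{\rho_s}\rho,\qquad b:=-\omega G'=1-\int_{B_r}G,$$
and
$$\alpha:=\frac2{n-2}\in(0,2],\qquad\lambda:=\chi-\alpha .$$
Integrating $-\omega G'=1+O(r^2)$ gives $\omega G=\frac r{n-2}+O(r^2)$. Since $a=2(\omega G)_r$, we obtain
$$\rho\asymp r^2,\qquad\rho\,ds=G\,dx,\qquad 0\le b\le1,\qquad b_s=-\rho,\qquad b|_{s=0}=0,\qquad|a-\alpha|+|1-b|\le C\sqrt\rho.\tag{4.1}$$
In particular, $\rho$ decays exponentially as $s\to-\infty$. Integrals without limits are taken over $s\in(-\infty,0)$, and a dot denotes $\rho\,\partial_t$. Our unknowns are $V=v/G$ and
$$M:=1-\int_{\Omega\setminus B_r}u,\qquad\mu:=M_s=\frac{\rho u}G,\qquad\psi:=\ln V,\qquad w:=\psi_s,\qquad y:=\frac\mu V=\frac{\rho u}v .$$
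Then $M\to m$ as $s\to-\infty$, and
$$\int\mu=1-m,\qquad\int\rho(1-M)\le C\int\rho\mu,\qquad\int\rho\mu=\int a\rho(1-M).\tag{4.2}$$

**Lemma 4.1.** *With $\kappa:=(\chi-1)b-a$ and $j:=\mu_s+\kappa\mu-\chi\mu w$, we have*
$$\dot M=j,\qquad\dot V=V_{ss}-bV_s+\mu,\tag{4.3}$$
$$\dot\mu=j_s-aj,\qquad\dot\psi=w_s+w^2-bw+y,\qquad\dot w=\partial_s\dot\psi-a\dot\psi .\tag{4.4}$$
*At $s=0$ we have $M=1$ and $j=w=0$.*

*Proof.* For radial $f$ we have $\rho\Delta f=f_{ss}+bf_s$, and $G_s=-bG$. So the equation $GV_t=G\Delta V+2\nabla G\cdot\nabla V+u$ gives the second identity in (4.3). Next, $M_t=\omega(u_r-\chi uv_r/v)$ can be written as $\dot M=\mu\,\partial_s\ln(u/v^\chi)$. Inserting $u=\mu G/\rho$ and $v=GV$ gives the first identity. The rest follows by differentiation and from the boundary conditions. $\square$

For a $C^2$ function $F=F(M,V)$ we write
$$\mathcal Q[F]:=-\big(F_{MM}\mu^2+2F_{MV}\mu V_s+F_{VV}V_s^2\big)-\chi F_M\mu w+(\lambda F_M+F_V)\mu .$$
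The chain rule, (4.1) and (4.3) give
$$\dot F=\partial_s(\partial_sF-bF)-\rho F+\mathcal Q[F]+(\chi b-a-\lambda)F_M\mu,\qquad|\chi b-a-\lambda|\le C\sqrt\rho .\tag{4.5}$$

To cut off the origin, fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $(-\infty,-2]$ and $\zeta=1$ on $[-1,0]$, and put $\zeta_L(s):=\zeta(s/L)^8$. By Lemma 2.2, every $F\in C^0([0,1]\times[0,C_0])$ satisfies
$$\int_0^t\!\!\int\zeta_L'\,b\,F(M,V)\to\int_0^tF(m,\tilde m)\qquad\text{as }L\to\infty .\tag{4.6}$$
It is through (4.6) that the point mass enters our estimates. The goal of the next two sections is the inequality
$$\int_0^T(1-m)\le Ce^{CT}\Big\{\mathcal E+\int_0^T(m-\tilde m)\Big\}\qquad\text{for all }T<T_0 .\tag{4.7}$$

## 5 A functional of order zero for moderate $\chi$

**Lemma 5.1.** *If (1.6) holds, then (4.7) is valid.*

*Proof.* Let $p:=\frac1{1+(1+\chi)^2}$. Then (1.6) says precisely that
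$$\sqrt{2\lambda p}=(1+c_0)\Big(p+\frac12\Big)\qquad\text{for some }c_0>0 .$$
By the strong maximum principle, $M>0$ for $t>0$. We may therefore apply (4.5) to
$$F:=1-M^p\sqrt V+\tfrac12(V-1)=\tfrac12\big(\sqrt V-M^p\big)^2+\tfrac12\big(1-M^{2p}\big)\ge0 .$$
Here
$$\mathcal Q[F]=-M^p\sqrt V\Big\{p(1-p)\frac{\mu^2}{M^2}-p(1+\chi)\frac{\mu w}M+\frac{w^2}4\Big\}+\Big\{\frac12-\lambda pM^{p-1}\sqrt V-\frac{M^p}{2\sqrt V}\Big\}\mu .$$
The first bracket is a square by our choice of $p$. The second is at most $\frac12-\sqrt{2\lambda p}\,M^{p-\frac12}$. Also $\partial_sF=F_M\mu\le0$ at $s=0$.

We multiply (4.5) by $\zeta_L$, integrate, and let $L\to\infty$, using (4.6) and $\int|\zeta_L''|\to0$. For $\mathcal F:=\int\rho F$ this gives
$$\mathcal F(t)-\mathcal F(0)\le\int_0^t\Big\{F(m,\tilde m)+\frac{1-m}2-(1+c_0)\big(1-m^{p+\frac12}\big)+C\int\sqrt\rho\,\partial_sM^p\Big\}.$$
Let $\nu>0$. Treating small $m$ separately, we see that
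$$F(m,\tilde m)+\frac{1-m}2-\big(1-m^{p+\frac12}\big)\le m^p\big(\sqrt m-\sqrt{\tilde m}\big)\le\nu(1-m)+C_\nu(m-\tilde m).$$
Next we integrate by parts and split the half-line at a very negative point. Since $1-M^p\le\min\{1-m,2F\}$, we get
$$\int\sqrt\rho\,\partial_sM^p\le C\int\sqrt\rho\,(1-M^p)\le\nu(1-m)+C_\nu\mathcal F .$$
As $1-m^{p+\frac12}\ge\frac12(1-m)$, a small choice of $\nu$ leads to
$$\mathcal F(t)+\frac{c_0}4\int_0^t(1-m)\le\mathcal F(0)+C\int_0^t\mathcal F+C\int_0^t(m-\tilde m).$$
Finally, $F\le(V-1)^2+2(1-M)$, so $\mathcal F(0)\le C\mathcal E$ by (4.2). Gronwall's lemma yields (4.7). $\square$

## 6 A weighted entropy inequality for large $\chi$

In this section and the next we assume that
$$\chi\ge4\qquad\text{and}\qquad\alpha\le\eta_0\sqrt\chi,$$
where $\eta_0\in(0,\frac1{10}]$ is an absolute constant that will be chosen small. This is (1.5) with $\chi_*=4/\eta_0^2$. Numbered constants $c_1,c_2,\dots$ are absolute and independent of $\eta_0$. We abbreviate
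$$k:=1-\frac1\chi,\qquad\theta:=k-\frac\alpha\chi\in[0.7,1),\qquad\gamma:=\alpha+\frac{\alpha^2}4,\qquad\beta:=\frac{\eta_0}\chi,$$
$$\Lambda:=\ln\Big(1+\frac y\beta\Big),\qquad\sigma:=w_s+y-\frac\alpha2w .$$
Then $\lambda=\chi\theta+1$, and by (4.1),
$$j=\mu_s+\chi\mu(\theta-w)+O(\sqrt\rho)\,\mu .\tag{6.1}$$
Dissipation and lower-order terms will be measured by
$$\mathcal D_0:=\frac{j^2}{\chi(\mu+\beta V)}+V(\sigma^2+w^2)+\mu\big(1+w^2+V^{-\frac12}\big),\qquad\mathcal D:=\mathcal D_0+Vw^4+\frac{\mu y}\chi,$$
$$\mathcal R:=\mu+Vw^2+(V-1)^2+1-M,\qquad\mathcal B:=\mathcal D^{\frac12}\mathcal R^{\frac12}+\mathcal D^{\frac34}\mathcal R^{\frac14}.$$

We first collect some elementary bounds. Since $V\le C_0$, we have $Vw_s^2\le C\mathcal D$ and
$$(\mu+\beta V)(\Lambda^2+\psi^2)\le C\mu\big(1+\sqrt y+V^{-\frac14}\big)+(V-1)^2\le C\big(\mathcal R+\sqrt{\mathcal R\mathcal D}\big).$$
Consequently,
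$$\mu(1+|w|+|\psi|)+|j|\Big(\Lambda+|\psi|+\frac\mu{\mu+\beta V}\Big)+V|w|\big(|w|+w^2+|w_s|+y\big)\le C\mathcal B .\tag{6.2}$$
From $\mu^2=V\mu y$ and $(Vw^2)^2=V\cdot Vw^4$ we also obtain
$$\mathcal R\le C\big(1+\mathcal D^{\frac12}\big),\qquad\mathcal B\le C\big(\mathcal D^{\frac12}+\mathcal D^{\frac78}\big).\tag{6.3}$$

We write $\mathcal O$ for any term bounded in modulus by $C(\sqrt\rho\,\mathcal B+\rho\mathcal R)$. By Young's inequality,
$$|\mathcal O|\le\nu\mathcal D+C_\nu\rho\mathcal R\qquad\text{for each }\nu>0 .\tag{6.4}$$
All terms caused by the variable coefficients $a$ and $b$ will be of this type, by (4.1) and (6.2). We call a function $J$ an *admissible flux* if $|J|\le C(\mathcal B+\mathcal D^{\frac12})$ everywhere and $J\le0$ at $s=0$.

The following lemma contains the main cancellation.

**Lemma 6.1.** *Let $\Phi(y):=(y+\beta)\Lambda-y\ge0$, let $Q(w):=\frac12w^3+(\alpha-\frac12)w^2$, and put*
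$$e_1:=\frac1\chi V\Phi(y)-k\mu\psi+\frac12Vw^2 .$$
*Then there is an admissible flux $J_1$ such that*
$$\dot e_1\le\partial_sJ_1-\frac{j^2}{2\chi(\mu+\beta V)}-V\sigma^2+\gamma Vw^2-\mu Q'(w)+(\theta+k\alpha\psi)j+c_1\sqrt{\eta_0}\,\mathcal D+\mathcal O .$$

*Proof.* We have $\Phi'=\Lambda$ and $\Phi-y\Phi'=\beta\Lambda-y$. With $z:=kw-\theta$, (4.4) gives
$$\begin{aligned}\dot e_1={}&\partial_s\Big\{\Big(\frac\Lambda\chi-k\psi\Big)j+Vw\dot\psi\Big\}+\Big(z-\frac{\Lambda_s}\chi\Big)j-\frac\alpha\chi\Lambda j+(\theta+k\alpha\psi)j\\&+\frac\beta\chi V\Lambda\dot\psi-V\dot\psi\Big(w_s+y+\frac{w^2}2+aw\Big)+\mathcal O .\end{aligned}\tag{6.5}$$

By (6.1), $(\mu+\beta V)\Lambda_s=\mu_s-\mu w=j+\chi\mu z+O(\sqrt\rho)\mu$. Using this twice, we find
$$\Big(z-\frac{\Lambda_s}\chi\Big)j=-\frac{j^2}{\chi(\mu+\beta V)}+\frac{\beta Vzj}{\mu+\beta V}+\mathcal O\le-\frac{j^2}{\chi(\mu+\beta V)}+\beta Vz\Lambda_s+\mathcal O .$$
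Here
$$\beta Vz\Lambda_s=\partial_s(\beta Vz\Lambda)-\beta V\Lambda(wz+kw_s).$$
Since $\beta\Lambda\le\sqrt{\beta y}$, the terms that contain $\beta V\Lambda$ outside a derivative satisfy
$$\beta V\Lambda\Big|\frac{\dot\psi}\chi-wz-kw_s\Big|\le c_2\sqrt{\beta\mu V}\,\big(|\sigma|+y+|w|+w^2\big)\le c_3\sqrt{\beta\chi}\,\mathcal D=c_3\sqrt{\eta_0}\,\mathcal D .$$

Next, $(1+\tau)\ln^2(1+\tau)\le c_4\tau^{5/4}$ for $\tau\ge0$. Hence
$$(\mu+\beta V)\Lambda^2\le c_4\,\mu\,(y/\beta)^{\frac14}\le c_4(\chi/\beta)^{\frac14}\mathcal D .$$
Because $\alpha^2\le2\eta_0\sqrt\chi$, it follows that
$$\frac\alpha\chi\Lambda|j|\le\frac{j^2}{2\chi(\mu+\beta V)}+\frac{\alpha^2}{2\chi}(\mu+\beta V)\Lambda^2\le\frac{j^2}{2\chi(\mu+\beta V)}+c_4\,\eta_0^{3/4}\,\mathcal D .$$

It remains to treat the last product in (6.5). Put
$$A_1:=w^2+\Big(\frac\alpha2-1\Big)w,\qquad A_2:=\frac{w^2}2+\frac{3\alpha}2w .$$
Up to $\mathcal O$, that product is $V(\sigma+A_1)(\sigma+A_2)$. We have $A_1+A_2=Q'(w)$, and the definition of $\sigma$ gives
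$$V\sigma Q'(w)=\partial_s\big(VQ(w)\big)+\mu Q'(w)-VwQ(w)-\frac\alpha2VwQ'(w).$$
In the remaining polynomial, the quartic and cubic terms cancel:
$$A_1A_2-wQ(w)-\frac\alpha2wQ'(w)=-\gamma w^2 .$$
Therefore
$$V\dot\psi\Big(w_s+y+\frac{w^2}2+aw\Big)=V\sigma^2+\mu Q'(w)-\gamma Vw^2+\partial_s\big(VQ(w)\big)+\mathcal O .$$

This proves the claim with
$$J_1:=\Big(\frac\Lambda\chi-k\psi\Big)j+Vw\dot\psi+\beta Vz\Lambda-VQ(w).$$
This flux is bounded by $C\mathcal B$, by (6.2) and $\beta V\Lambda\le\mu$. At $s=0$ it equals $-\theta\beta V\Lambda\le0$. $\square$

Up to a flux, the two additional terms in $\mathcal D$ are controlled by $\mathcal D_0$.

**Lemma 6.2.** *With the admissible flux $J_2:=2Vw^3-\frac2\chi\mu w$, we have*
$$\mathcal D\le c_5\mathcal D_0+\partial_sJ_2+\mathcal O .$$

*Proof.* The definition of $\sigma$ and (6.1) yield
$$Vw^4=\partial_s(Vw^3)-3Vw^2\sigma+3\mu w^2-\frac{3\alpha}2Vw^3,$$
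$$\mu y=-\partial_s(\mu w)+\mu\sigma+jw+\chi\mu w(w-\theta)+\frac\alpha2\mu w+\mathcal O .$$
In the first identity, Young's inequality bounds the last three terms by $\frac12Vw^4+c_6\mathcal D_0$. In the second we use
$$\mu\sigma\le\frac12\mu y+\frac12V\sigma^2,\qquad|jw|\le\frac{j^2}{\mu+\beta V}+(\mu+\beta V)w^2,$$
and divide by $\chi$. $\square$

We now construct a function of $(M,V)$ that compensates the indefinite terms in Lemma 6.1. Let
$$\eta_1:=\frac1{200},\qquad\xi:=2\alpha-1-k\alpha,\qquad\theta_1:=\theta+\frac{3\theta+\xi}\chi>\theta .$$
For small values of $V$ we truncate the logarithm. Given $\eta_2\in(0,\frac12)$, let $\ell\in C^2([0,\infty))$ be concave, with $\ell(V)=\ln V$ for $V\ge\eta_2$ and $\ell'(V)\le\frac1V$ for all $V>0$. Then $\ln V\le\ell(V)\le V-1$.

Large values of $V$ will be penalized by means of
$$f(M):=\frac{(\chi+2)^2}{\chi\lambda}\Big(\frac{1+\chi M}{1+\chi}\Big)^{\frac1{\chi+2}},\qquad h(E):=K_0E_+^3\,e^{\chi^2E},\qquad V_*:=f(1)+\frac1\chi,$$
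with a large constant $K_0$. Direct computation shows that, for $M\in[0,1]$,
$$f''=-(\chi+1)\frac{f'^2}f,\qquad\lambda f'\ge1+\frac1{\chi+1},\qquad f(M)>\max\Big\{M,\frac14\Big\},\qquad h''\ge\chi^2h' .\tag{6.6}$$
Moreover, $1<V_*\le\min\{5,1+\frac{c_7}\chi\}$. Finally, we set
$$F:=(\gamma+\eta_1)(V\ln V-V+1)+\eta_1\big(\sqrt V-1\big)^2+k\alpha\big(V-1-M\ell(V)\big)+\theta_1(1-M)+h\big(V-f(M)\big).$$
On $[0,1]\times(0,C_0]$ we have
$$|F|\le C\big((V-1)^2+1-M\big),\qquad|F_M|+\sqrt V\,|F_V|\le C .\tag{6.7}$$

**Lemma 6.3.** *If $\eta_0$ is small enough, we can choose $K_0$ and $\eta_2$ with the following property. There are an admissible flux $J_3$ and an affine function $g$ such that*
$$\begin{aligned}\dot F+\gamma Vw^2-\mu Q'(w)+(\theta+k\alpha\psi)j\le{}&\partial_s(J_3-bF)-\eta_1Vw^2\\&-\mu\Big\{(w-\theta)^2+\frac{\eta_1}2V^{-\frac12}\Big\}+g(M)\mu+\mathcal O\end{aligned}\tag{6.8}$$
*and*
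$$F(m,\tilde m)+\int_m^1g(M)\,dM\le-\frac{1-m}{20}+C(m-\tilde m).\tag{6.9}$$

*Proof.* By (6.1),
$$(\theta+k\alpha\psi)j=\partial_s\big((\theta+k\alpha\psi)\mu\big)-k\alpha\mu w+(\theta+k\alpha\psi)\chi\mu(\theta-w)+\mathcal O .$$
By (4.5) and (6.7),
$$\dot F=\partial_s(\partial_sF-bF)+\mathcal Q[F]+\mathcal O .$$
We put $J_3:=(\theta+k\alpha\psi)\mu+\partial_sF$. At $s=0$ this equals $(\theta-\theta_1+k\alpha(\psi-\ell)-h'f')\mu\le0$. So $J_3$ is admissible, by (6.2) and (6.7).

The first four parts of $F$ satisfy
$$\mathcal Q[V\ln V-V+1]=-Vw^2+\mu\psi,\qquad\mathcal Q\big[(\sqrt V-1)^2\big]\le\mu\big(1-V^{-\frac12}\big),$$
$$\mathcal Q[V-1-M\ell]\le2V\ell'\mu w-\ell\mu\big(\chi(\theta-w)+1\big)+\mu(1-M\ell'),\qquad\mathcal Q[1-M]=-\mu\big(\chi(\theta-w)+1\big).$$
For the last part let $E:=V-f(M)$. Where $E>0$ we have $V>f$, and (6.6) gives
$$\begin{aligned}\mathcal Q[h(E)]&=-h''E_s^2+h'f''\mu^2+\frac{\chi h'f'\mu}V(E_s+f'\mu)+h'(1-\lambda f')\mu\\&\le-h'\Big\{\chi^2E_s^2-\frac{\chi f'\mu|E_s|}f+\frac{f'^2\mu^2}f\Big\}-\frac{h'\mu}{\chi+1}\ \le\ -\frac{h'\mu}{\chi+1}.\end{aligned}$$
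Where $E\le0$, both sides vanish.

Now we add these contributions. Where $V\ge\eta_2$, the terms $\chi\mu\psi(\theta-w)$ cancel. The choice of $\theta_1$ ensures that
$$-\tfrac32w^2-\xi w-(\theta_1-\theta)\chi(\theta-w)=-\tfrac32(w-\theta)^2-\tfrac32\theta^2-\xi\theta .$$
So, apart from the flux and $\mathcal O$, the left side of (6.8) is at most
$$-\eta_1Vw^2+\mu\Big\{-\tfrac32(w-\theta)^2-\eta_1V^{-\frac12}+g_0+(\gamma+\eta_1-k\alpha)\psi-k\alpha M\ell'-\frac{h'}{\chi+1}\Big\},\tag{6.10}$$
where $g_0:=\eta_1+k\alpha-\theta_1-\frac32\theta^2-\xi\theta$.

Where $V<\eta_2$, the bound (6.10) holds with an error that comes from replacing $\ell$ by $\psi$ and $V\ell'w$ by $w$. Since $0\le\ell-\psi\le|\psi|$ and $0\le V\ell'\le1$ there, this error is at most
$$c_8\chi\mu(1+|\psi|)(1+|w-\theta|)\le\tfrac12\mu(w-\theta)^2+c_9\chi^2\mu(1+|\psi|)^2 .$$
We fix $\eta_2$ so small that the last term is at most $\frac{\eta_1}2\mu V^{-1/2}$ for $V<\eta_2$.

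If $V\le V_*$, the last three terms in the bracket in (6.10) have sum at most
$$(\gamma+\eta_1-k\alpha)\ln V_*-\frac{k\alpha M}{V_*}.$$
If $V_*<V\le C_0$, then $E\ge\frac1\chi$, and the same bound holds once $K_0$ is large. This proves (6.8) with
$$g(M):=g_0+(\gamma+\eta_1-k\alpha)\ln V_*-\frac{k\alpha M}{V_*}.$$

To verify (6.9), note that $\ell\ge\ln$, $\gamma\ge k\alpha$ and $f(\tilde m)>\tilde m$. Hence
$$F(\tilde m,\tilde m)\le(\gamma+2\eta_1-k\alpha+\theta_1)(1-\tilde m).$$
Also $|F_M|\le C$ and $\int_m^1M\,dM\ge\frac12(1-m)$. So the left side of (6.9) is at most
$$-\big\{\Theta-\eta_1(3+\ln V_*)\big\}(1-m)+C(m-\tilde m),$$
where
$$\Theta:=\frac32\theta^2+\xi\theta-\gamma-(\gamma-k\alpha)\ln V_*+\frac{k\alpha}{2V_*}\ \ge\ \Big(\frac32k^2-k\Big)+\Big(\frac\alpha2-\frac{\alpha^2}4\Big)-c_{10}\frac\alpha\chi .$$
Since $k\ge\frac34$, $\alpha\le2$ and $\frac\alpha\chi\le\eta_0$, we obtain $\Theta\ge\frac3{32}-c_{10}\eta_0$. This is at least $\frac1{12}$ for small $\eta_0$. As $\eta_1(3+\ln V_*)\le\frac1{40}$, (6.9) follows. $\square$

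One more term handles the region away from the origin. Let $\varphi$ solve
$$\kappa\varphi-\varphi_s=\sqrt\rho\quad\text{on }(-\infty,0],\qquad\varphi(0)=1 .$$
Since $\kappa-\frac a2\to\chi\theta-\frac\alpha2>0$ as $s\to-\infty$, the quotient $\varphi/\sqrt\rho$ is positive and has a positive limit. Thus $\varphi\asymp\sqrt\rho$. By (4.3) and $\mu|w|=\sqrt{\mu y}\sqrt{Vw^2}$,
$$\varphi\,\rho\,\partial_t(1-M)=-\partial_s(\varphi\mu)-\sqrt\rho\,\mu+\chi\varphi\mu w\le-\partial_s(\varphi\mu)-\sqrt\rho\,\mu+\nu\mathcal D+C_\nu\rho Vw^2\tag{6.11}$$
for each $\nu>0$. The flux $-\varphi\mu$ is admissible. With a large constant $K$, our functional is
$$\mathcal F:=\int\rho e,\qquad e:=e_1+F+K\varphi(1-M).$$
Since $e\ge-C(1+\mu)$, it is well-defined with values in $(-\infty,\infty]$.

**Lemma 6.4.** *If $K$ is large enough, then*
$$c\int\rho\mathcal R\le\mathcal F\le C\int\rho\big(\mathcal R+\mu\ln(1+y)+\mu|\psi|\big).$$
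*In particular, $\mathcal F(0)\le C\mathcal E$.*

*Proof.* The upper bound follows from $\Phi\le y\Lambda$ and (6.7). By (4.1) and (4.2) it implies the last claim.

For the lower bound we may assume that $\int\rho Vw^2<\infty$. An integration by parts gives
$$\int\rho\mu\psi_+=\int\rho(1-M)\big(a\psi_++w\mathbf 1_{\{V>1\}}\big).$$
If $K$ is so large that $K\varphi\ge|a-\alpha|\ln C_0$, then
$$\mathcal F\ge\int\rho\Big\{\tfrac12Vw^2-(1-M)|w|\mathbf 1_{\{V>1\}}+F-k\alpha(1-M)\psi_+\Big\}.$$
Where $V>1$, we use
$$(1-M)|w|\le\tfrac25Vw^2+\tfrac58(1-M),\qquad V-1-M\psi-(1-M)\psi\ge0 .$$
Where $V\le1$, we use $V\ln V-V+1\ge\frac12(1-V)^2$ and
$$k\alpha(V-1-M\ell)\ge-\alpha(1-M)(1-V)\ge-\frac\gamma2(1-V)^2-\frac{\alpha^2}{2\gamma}(1-M),\qquad\frac{\alpha^2}{2\gamma}\le\frac23 .$$
Since $\theta_1\ge0.7$, in both cases the bracket is at least
$$\tfrac1{10}Vw^2+\eta_1\big(\sqrt V-1\big)^2+\tfrac1{30}(1-M).$$
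The last identity in (4.2) completes the proof. $\square$

We can now combine these lemmas.

**Lemma 6.5.** *For suitable $\eta_0$ and $K$, and for all $t\in(0,T_0)$,*
$$\mathcal F(t)+c\int_0^t\!\!\int\mathcal D\le\mathcal F(0)+C\int_0^t\!\!\int\rho\big(Vw^2+(V-1)^2\big)+C\int_0^t(m-\tilde m)<\infty .\tag{6.12}$$
*Consequently, (4.7) is valid under (1.5).*

*Proof.* We add the inequality of Lemma 6.1 and (6.8), and we write $g=(g+\frac1{20})-\frac1{20}$. The negative terms then have sum at most $-c_{11}\mathcal D_0$. We apply Lemma 6.2 and fix $\eta_0$ so small that Lemma 6.3 applies and $c_1\sqrt{\eta_0}\le c_{11}/(2c_5)$. By (6.4),
$$\dot e_1+\dot F\le\partial_s(J-bF)-c\mathcal D+\big(g(M)+\tfrac1{20}\big)\mu+C_1\rho\mathcal R$$
with an admissible flux $J$ and a constant $C_1$ that does not depend on $K$.

By (4.2) we can fix $K$ such that Lemma 6.4 holds and
$$C_1\int\rho(\mu+1-M)\le K\int\sqrt\rho\,\mu .$$
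Adding $K$ times (6.11) with small $\nu$, and modifying $J$ and $c$, we arrive at
$$\dot e\le\partial_s(J-bF)-c\mathcal D+\big(g(M)+\tfrac1{20}\big)\mu+C_1\rho\mathcal R-K\sqrt\rho\,\mu+C\rho Vw^2 .$$

We multiply this by $\zeta_L$ and integrate in $s$ and in time. The boundary term at $s=0$ is nonpositive. The derivative $\zeta_L'$ is supported in an interval of length $L$ and satisfies $\zeta_L'\le CL^{-1}\zeta_L^{7/8}$. So (6.3) and Young's inequality give
$$\int\zeta_L'|J|\le\frac c2\int\zeta_L\mathcal D+\frac CL\qquad\text{for }L\ge1 .$$
By (6.3) we also have $\rho\mathcal R\le\nu\mathcal D+C_\nu\rho$, and $\int\zeta_L\rho e$ is bounded from below. Hence $\int_0^t\int\zeta_L\mathcal D$ remains bounded as $L\to\infty$. Therefore $\mathcal D$ and $\rho\mathcal R$ are integrable, and we may pass to the limit in every term.

By (4.6), the terms $-\partial_s(bF)$ and $(g(M)+\frac1{20})\mu$ together contribute
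$$\int_0^t\Big\{F(m,\tilde m)+\int_m^1\Big(g(M)+\frac1{20}\Big)dM\Big\}.$$
This is at most $C\int_0^t(m-\tilde m)$ by (6.9), which proves (6.12).

Finally, $1-m\le\int\mathcal D$. So Lemma 6.4 and Gronwall's lemma turn (6.12) into (4.7). $\square$

## 7 Absorption of the entire mass

The exponential factor in (4.7) comes from the first integral on the right of (6.12). Up to dissipation, this integral is controlled by finitely many modes of $v-G$, and these are damped.

**Lemma 7.1.** *Assume (1.5). There is $E_*>0$ such that every global solution with point mass for which $\tilde m=m$ and $\mathcal E\le E_*$ satisfies $\int_0^\infty(1-m)\le C\mathcal E$.*

*Proof.* Let $\phi_i$ be the radial Neumann eigenfunctions of $-\Delta$ in $\Omega$, with eigenvalues $\lambda_i\ge0$. Put
$$X_i:=\int_\Omega(v-G)\phi_i=\int\rho(V-1)\phi_i .$$

We claim that for each $\nu>0$ there is $N$ such that every $Z$ with $Z_s\in W^{1,2}(-\infty,0)$ satisfies
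$$\int\rho(Z^2+Z_s^2)\le\nu\int(Z_s^2+Z_{ss}^2)+N\sum_{i\le N}\Big(\int\rho Z\phi_i\Big)^2 .$$
Otherwise there are counterexamples $Z_N$ for which the left side equals one. They are locally bounded in $W^{2,2}$, they satisfy $|Z_N|\le C(1+|s|)$, and their derivatives are bounded in $L^2$. Since $\rho$ decays exponentially, a subsequence converges in the norm on the left to some $Z\ne0$. Then $GZ\in L^1(\Omega)$ is radial and orthogonal to every $\phi_i$, which is impossible.

We apply the claim to $Z=V-1$, noting that $V_s^2+V_{ss}^2\le C\mathcal D$. Where $V\ge\frac12$ we have $Vw^2\le2V_s^2$. Where $V<\frac12$ we have $\rho Vw^2\le\nu Vw^4+C_\nu\rho(V-1)^2$. So for each $\nu>0$ there are $N$ and $C_\nu$ such that
$$\int\rho\big(Vw^2+(V-1)^2\big)\le\nu\int\mathcal D+C_\nu\sum_{i\le N}X_i^2 .\tag{7.1}$$
We fix $\nu$ so small that the first term can be absorbed in (6.12). By Lemma 6.4, (4.2) and (7.1), we also have
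$$\mathcal F\le C\int\mathcal D+C\sum_{i\le N}X_i^2 .$$

Since $\tilde m=m$ and $(1+\lambda_i)\int_\Omega G\phi_i=\phi_i(0)$, (2.1) gives
$$X_i'=-(1+\lambda_i)X_i+\int_\Omega u\,\big(\phi_i-\phi_i(0)\big).$$
The last integral is bounded in modulus by $C\int_\Omega|x|^2u\le C\mathcal F$. Thus $(X_i^2)'\le-X_i^2+C\mathcal F^2$ for $i\le N$.

For large $K'$, the function $\mathcal L:=\mathcal F+K'\sum_{i\le N}X_i^2$ is locally bounded and satisfies $\mathcal L(0)\le C\mathcal E$. By the above,
$$\mathcal L(t)+c\int_0^t(\mathcal L+1-m)\le\mathcal L(0)+\int_0^t\big(C\mathcal L^2-c\mathcal L\big)\qquad\text{for all }t>0 .$$
The right side is continuous and dominates $\mathcal L(t)$, so it is nonincreasing as long as it is below $c/C$. If $\mathcal E$ is small, it therefore never exceeds $\mathcal L(0)$. This proves the lemma. $\square$

## 8 Choice of initial data. Proof of Theorem 1.1

It remains to check that the smallness assumption can be met.

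**Lemma 8.1.** *Let $U\in C_0^\infty(B_1)$ be radial and nonnegative with $\int_{B_1}U=1$. Put $u_0:=\varrho^{-n}U(\cdot/\varrho)$ and $v_0:=(1-\Delta)^{-1}u_0$, with Neumann boundary conditions. For small $\varrho>0$, (1.2) holds, $v_0<2G$, and $\mathcal E\le C(U)\varrho^2$.*

*Proof.* In $B_\varrho$ we have $v_0\asymp\varrho^{2-n}$ and $|\nabla v_0|\le C\varrho^{1-n}$, with constants depending on $U$. Outside $B_\varrho$ we have $v_0=c_\varrho G$. Since $v_0$ and $G$ both have integral one, $c_\varrho=1+O(\varrho^2)$.

The quotient $V=v_0/G$ satisfies $\partial_s(GV_s)=-G\mu\le0$, and $V_s=0$ at $s=0$. So $V$ is nondecreasing, and $V\le c_\varrho<2$.

In $B_\varrho$ we have $V\asymp(r/\varrho)^{n-2}$, $r|\nabla\ln V|\le C$ and $r^2u_0/v_0\le C$. Since $\int_{B_\varrho}G\le C\varrho^2$, each integral in $\mathcal E$ is $O(\varrho^2)$. $\square$

The quantity $\mathcal E$ depends continuously on the data in the $C^1$ topology. So all nearby radial data with $u_0\ge0$ and unit mass are admissible as well.

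*Proof of Theorem 1.1.* By Lemmas 5.1 and 6.5, every solution with point mass satisfies (4.7). For $T\le1$ this implies
$$T\le C_2\mathcal E+(1+C_2)\int_0^Tm$$
with some $C_2>0$. We take $E_*\le\frac1{2C_2}$, and under (1.5) also so small that Lemma 7.1 applies. Then
$$\frac1T\int_0^Tm\ge\frac1{2(1+C_2)}\qquad\text{for all }T\in[2C_2\mathcal E,1]\text{ with }T<T_0 .\tag{8.1}$$

In view of Lemma 3.1, this gives the estimate in (i). Uniform integrability would force $m=0$ a.e. in $(0,1)$, so it cannot hold. Part (ii) follows from (4.7) and Lemma 7.1, because $\tilde m=m$ for scheme (II).

The local classical solution of (1.1) has $m\equiv0$. By (8.1), its maximal existence time is at most $2C_2\mathcal E$. It can cease to exist only through unboundedness of $u$ ([15]), which proves (iii). Finally, we decrease $E_*$ if necessary to ensure that $CE_*\le1$. $\square$

*Verification of Remark 1.2 (i).* With $A=1+(1+\chi)^2$, the right side of (1.6) equals $\frac A8+\frac12+\frac1{2A}$, which is convex in $\chi>0$. At $\chi=\frac32,2,3,4$ it takes the values $\frac{1369}{928},\frac95,\frac{361}{136},\frac{49}{13}$. This gives the stated dimensions. For large $n$, (1.5) covers all $\chi\ge4$. $\square$

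## References

[1] Ahn, J., Hwang, S.: *Boundedness in 2D fully parabolic Keller-Segel-fluid system with signal-dependent sensitivity.* arXiv:2612.21636 (2026)

[2] Davies, E.B.: *Heat Kernels and Spectral Theory.* Cambridge University Press, 1989

[3] Flüchter, G.: *Formation and behavior of Dirac singularities in the parabolic-elliptic Keller-Segel system in dimensions $n\ge3$.* arXiv:2605.00110 (2026)

[4] Fujie, K.: *Boundedness in a fully parabolic chemotaxis system with singular sensitivity.* J. Math. Anal. Appl. **424**, 675-684 (2015)

[5] Fujie, K., Senba, T.: *A sufficient condition of sensitivity functions for boundedness of solutions to a parabolic-parabolic chemotaxis system.* Nonlinearity **31**, 1639-1672 (2018)

[6] Herrero, M.A., Velázquez, J.J.L.: *A blow-up mechanism for a chemotaxis model.* Ann. Scuola Norm. Sup. Pisa Cl. Sci. **24**, 633-683 (1997)

[7] Jäger, W., Luckhaus, S.: *On explosions of solutions to a system of partial differential equations modelling chemotaxis.* Trans. Amer. Math. Soc. **329**, 819-824 (1992)

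[8] Ladyženskaja, O.A., Solonnikov, V.A., Ural'ceva, N.N.: *Linear and Quasi-linear Equations of Parabolic Type.* Amer. Math. Soc., 1968

[9] Lankeit, J.: *A new approach toward boundedness in a two-dimensional parabolic chemotaxis system with singular sensitivity.* Math. Meth. Appl. Sci. **39**, 394-404 (2016)

[10] Lankeit, J., Winkler, M.: *A generalized solution concept for the Keller-Segel system with logarithmic sensitivity: Global solvability for large nonradial data.* arXiv:1701.07391 (2017)

[11] Le, M.: *An improvement toward global boundedness in a fully parabolic chemotaxis with singular sensitivity in any dimension.* arXiv:2506.19318 (2025)

[12] Luckhaus, S., Sugiyama, Y., Velázquez, J.J.L.: *Measure valued solutions of the 2D Keller-Segel system.* Arch. Ration. Mech. Anal. **206**, 31-80 (2012)

[13] Nagai, T., Senba, T.: *Global existence and blow-up of radial solutions to a parabolic-elliptic system of chemotaxis.* Adv. Math. Sci. Appl. **8**, 145-156 (1998)

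[14] Winkler, M.: *Aggregation vs. global diffusive behavior in the higher-dimensional Keller-Segel model.* J. Differential Equations **248**, 2889-2905 (2010)

[15] Winkler, M.: *Global solutions in a fully parabolic chemotaxis system with singular sensitivity.* Math. Meth. Appl. Sci. **34**, 176-190 (2011)

[16] Winkler, M.: *Unlimited growth in logarithmic Keller-Segel systems.* J. Differential Equations **309**, 74-97 (2022)

[17] Zhigun, A.: *Generalised supersolutions with mass control for the Keller-Segel system with logarithmic sensitivity.* arXiv:1804.05333 (2018)
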